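\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbD}{\mathbb D}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calE}{\mathcal E}
\newcommand{\calH}{\mathcal H}
\newcommand{\calS}{\mathcal S}
\newcommand{\calT}{\mathcal T}
\newcommand{\calV}{\mathcal V}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jap}[1]{\langle#1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Diff}{Diff}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

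\begin{document}

\title{Szeg\H{o}'s Theorem for Diffeomorphisms of the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Szeg\H{o}'s theorem and its higher order versions from M\"obius maps to arbitrary diffeomorphisms of the circle. The Schur function becomes a holomorphic family of univalent functions, and there are two exact sum rules, one for capacity and one for Loewner energy. They imply that square summable nonlinear perturbations of a rotation converge, in measure with respect to the angle. For the equation $\dot x=\omega+V(t,x)$ the coefficient sides are $\frac12\iint V^2$ and $\iint(V_x^2-V^2)$. We also solve the inverse problem: a holomorphic family of univalent functions on the half-plane comes from a vector field with $V_x\in L^2$ if and only if it obeys the Szeg\H{o} condition.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

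A sum rule equates a sum over the coefficients of a recursion with an integral over the spectral parameter. The model is Szeg\H{o}'s theorem for orthogonal polynomials on the unit circle (OPUC). Deift--Killip \cite{DK} and Killip--Simon \cite{KS} made such identities a basic tool for slowly decaying perturbations, and Gamboa, Nagel and Rouault \cite{GNR} explained their positivity by large deviations. That theory concerns linear equations. Here we show that Szeg\H{o}'s theorem is the M\"obius case of a theorem about all diffeomorphisms of the circle.

Let $\sigma$ be a probability measure of infinite support on $\bbT=\partial\bbD$. Let $\sigma'$ be the density of its absolutely continuous part, $\alpha_n$ its Verblunsky coefficients and $\mathfrak s$ its Schur function. Then \cite{OPUC}
\begin{equation}\label{1.1}
-\int\log\sigma'\,\frac{d\theta}{2\pi}=-\int\log(1-|\mathfrak s(e^{i\theta})|^2)\,\frac{d\theta}{2\pi}=-\sum_{n=0}^\infty\log(1-|\alpha_n|^2).
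\end{equation}
In particular the integral is finite exactly when $\alpha\in\ell^2$. Simon calls an equivalence of this kind a gem. Higher order sum rules insert a nonnegative trigonometric polynomial in the integral. Breuer, Simon and Zeitouni \cite{BSZ} derived them from matrix models and tested a gem conjectured by Lukic \cite{Lukic}, which Yan \cite{Yan} has since disproved. We take up the question that lies behind this work: what makes sum rules exist?

If $\Phi_n$ are the monic orthogonal polynomials and $z=e^{i\theta}$, the points $\zeta_n=z\Phi_n/\Phi_n^*$ of $\bbT$ obey $\zeta_{n+1}=zf_n(\zeta_n)$, where
\begin{equation}\label{1.2}
f_n(\zeta)=\frac{\zeta-\bar\alpha_n}{1-\alpha_n\zeta}.
\end{equation}
Now let the $f_n$ be any elements of $\Diff$, the group of smooth orientation preserving diffeomorphisms of $\bbT$. With $R_\theta$ the rotation by $\theta$, put
\begin{equation}\label{1.3}
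h_{N,\theta}=R_\theta\circ f_{N-1}\circ\dots\circ R_\theta\circ f_1\circ R_\theta\circ f_0 .
\end{equation}
The polynomials and the measure are gone. Their place is taken by conformal welding.

Let $\calS$ be the class of univalent functions $F$ on $\bbD$ with $F(0)=0$ and $F'(0)=1$. Every quasisymmetric homeomorphism $h$ of $\bbT$ can be written uniquely as $G_h^{-1}\circ F_h$. Here $F_h\in\calS$, and $G_h$ maps the outside of $\bbT$ conformally onto the outside of the Jordan curve $F_h(\bbT)$, fixing $\infty$. We use two functionals on $\calS$ with values in $[0,\infty]$:
\begin{equation}\label{1.4}
K(F)=\log\capa F(\bbD),\qquad I(F)=-12\log\det(1-\Gamma(F)^*\Gamma(F)),
\end{equation}
where $\Gamma(F)$ is the Grunsky matrix. $I$ is the Loewner energy of the boundary curve \cite{TT,Wang}. We write $K(h)$ and $I(h)$ for $K(F_h)$ and $I(F_h)$.

The functions $F_{h_{N,\theta}}$ continue analytically in $z=e^{i\theta}$ to the disk, and converge there to a family $F_z\in\calS$ that we call the \emph{Schur family}. With no condition on the sequence $(f_n)$, we prove (Theorem \ref{T3.1})
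\begin{equation}\label{1.5}
\int K(F_{e^{i\theta}})\frac{d\theta}{2\pi}=\sum_{n=0}^\infty K(f_n),\qquad
\int I(F_{e^{i\theta}})\frac{d\theta}{2\pi}=\sum_{n=0}^\infty I(f_n).
\end{equation}
For the maps \eqref{1.2} the first identity is \eqref{1.1} and the second is $0=0$. The higher order rules extend as well. The resulting gem (Theorem \ref{T3.2}) is
\begin{equation}\label{1.6}
\int (K+I)(F_{e^{i\theta}})\,d\theta<\infty\iff\sum_{n=0}^\infty\norm{\log f_n'}_{\dot H^{1/2}}^2<\infty .
\end{equation}
When this holds, $h_{N,\theta}$ converges modulo rotations, in measure with respect to $\theta$, to a homeomorphism $h_\theta$ with $\log h_\theta'\in H^{1/2}$. This is a nonlinear counterpart of the Deift--Killip theorem.

The theory is more complete in continuous time. Consider
\begin{equation}\label{1.7}
\dot x=\omega+V(t,x),\qquad t\ge0,\quad x\in\bbR/2\pi\bbZ,
\end{equation}
where $V$ is real and has mean zero in $x$. We attach to $V$ a holomorphic family $F_\omega\in\calS$ on the upper half-plane $\bbC_+$, its \emph{Weyl family}. For every smooth $V$ (Theorem \ref{T5.1}),
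\begin{equation}\label{1.8}
\int_\bbR K(F_\omega)\,d\omega=\frac12\iint V^2\,dx\,dt,\qquad
\int_\bbR I(F_\omega)\,d\omega=\iint(V_x^2-V^2)\,dx\,dt .
\end{equation}
Conversely, let $F$ be \emph{any} holomorphic family on $\bbC_+$ with values in $\calS$. Then (Theorem \ref{T6.1})
\begin{equation}\label{1.9}
\int_\bbR(K+I)(F_\omega)\,d\omega<\infty\iff
\begin{array}{l}F\text{ is the Weyl family of}\\ \text{some }V\text{ with }V_x\in L^2,\end{array}
\end{equation}
and $V$ can be chosen so that \eqref{1.8} holds. A smooth $V$ is determined by its Weyl family (Theorem \ref{T7.1}).

We draw on several earlier ideas. Combining a step-by-step identity with semicontinuity is the method of \cite{KS}; see also Sylvester--Winebrenner \cite{SW}. Averages over an inserted rotation occur, for $\mathrm{SL}(2,\bbR)$, in the Herman--Avila--Bochi formula \cite{AvB}. Denisov \cite{Den} studied linear evolutions that are square integrable in time, for almost every value of a parameter. The complex structure on $\Diff$ modulo rotations is due to Kirillov \cite{Kir}, and the analysis of $K$ and $I$ as K\"ahler potentials to Takhtajan--Teo \cite{TT}. Fan, Viklund and Wang \cite{FVW} study the growth of $I$ under composition, and Viklund--Wang \cite{VW} prove a different $L^2$ identity, for Loewner--Kufarev chains. Making the angle complex by gluing in an annulus goes back to Arnold; see \cite{BG}. Inverse scattering for vector fields is due to Manakov--Santini \cite{MS}, and was made rigorous for small data by Grinevich, Santini and Wu \cite{GSW}. Our use of holomorphic disks is in the spirit of S{\l}odkowski \cite{Slo} and LeBrun--Mason \cite{LM}. To our knowledge, \eqref{1.5}, \eqref{1.6}, \eqref{1.8} and \eqref{1.9} are new outside the M\"obius case.

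Section \ref{s2} sets up the action of $\Diff$ on $\calS$, and Section \ref{s3} proves the discrete results. Section \ref{s4} constructs the Weyl family, and Section \ref{s5} proves \eqref{1.8}. Sections \ref{s6} and \ref{s7} treat existence and uniqueness in the inverse problem.

The main results are \eqref{1.5}, \eqref{1.8} and \eqref{1.9}. Two questions are left open. For a general nonsmooth $V$ we prove only ``$\le$'' in \eqref{1.8}, and we do not prove that such a $V$ is determined by $F$.

\section{The Welding Functionals}\label{s2}

We identify $\bbT$ with $\bbR/2\pi\bbZ$ by $\zeta=e^{ix}$. For circle maps, $h'$ is the derivative in $x$. Subscripts $k\in\bbZ$ denote Fourier coefficients.

$\calS$ is compact under locally uniform convergence. A \emph{holomorphic family} is a map from a domain into $\calS$ whose Taylor coefficients are holomorphic. The coefficients are bounded, so a family on $\bbD$ or $\bbC_+$ has radial or vertical limits in $\calS$ almost everywhere. A functional $\ell:\calS\to\bbC$ is \emph{analytic} if it is continuous, and holomorphic along every holomorphic family. For $|\lambda|\le1$ put
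\[
F^{[\lambda]}(w)=F(\lambda w)/\lambda,\qquad F^{[0]}=\id .
\]
The set $\calS^\infty=\{F_h:h\in\Diff\}$ consists of the $F$ that extend to smooth embeddings of $\overline\bbD$ \cite{Kir}. It contains $F^{[\lambda]}$ for $|\lambda|<1$.

We will often use the Ahlfors--Bers theorem \cite{AB,AIM}: the normalized solution of $W_{\bar\zeta}=\mu W_\zeta$ depends holomorphically on $\mu$ in the unit ball of $L^\infty$. It is also continuous under a.e.\ convergence of $\mu$ when $\norm\mu_\infty$ stays away from $1$.

\begin{proposition}\label{P2.1}
There is a continuous map $(f,F)\mapsto f\star F$ from $\Diff\times\calS$ to $\calS$ with $f\star F_h=F_{h\circ f}$ for all quasisymmetric $h$. For fixed $f$, it takes holomorphic families to holomorphic families.
\end{proposition}

\begin{remark}
Since $\calS^\infty$ is dense, $f\star(g\star F)=(g\circ f)\star F$ and $R_\theta\star F=F^{[e^{i\theta}]}$ on all of $\calS$.
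\end{remark}

\begin{proof}
Extend $f$ to $\bbD$ by
\[
\tilde f(re^{ix})=r\exp\bigl((f'(x)-1)(r-1)+if(x)\bigr).
\]
This map is quasiconformal, fixes $0$, and has Beltrami coefficient tending to $0$ at $\bbT$. Let $\mu$ be the Beltrami coefficient of $\tilde f^{-1}\circ F^{-1}$ on $F(\bbD)$, extended by zero. Let $\Phi$ be a solution fixing $0$ and $\infty$. Then $\Phi\circ F\circ\tilde f$ is conformal on $\bbD$. We scale $\Phi$ so that this map lies in $\calS$, and call it $f\star F$. If $F=F_h$, then $\Phi$ is conformal outside $F(\overline\bbD)$, so $f\star F=F_{h\circ f}$.

Let $(f_j,F_j)\to(f,F)$. Then $\mu_j\to\mu$ on $F(\bbD)\setminus\{0\}$. If $y\notin F(\bbD)$, then $|F_j^{-1}(y)|\to1$ along the $j$ for which it is defined, so $\mu_j(y)\to0$. This gives continuity.

By continuity and Montel's theorem, it is enough to prove the last claim for families $E_z=F_z^{[r]}$, $r<1$, near a point $z_0$. Put $E=E_{z_0}$ and $\Psi_z=\id+\chi\,(E_z\circ E^{-1}-\id)$, where the cutoff $\chi$ equals $1$ near $E(\overline\bbD)$. For $z$ near $z_0$, $\Psi_z$ is a diffeomorphism of $\bbC$ that is conformal near $E(\overline\bbD)$, and its Beltrami coefficient is holomorphic in $z$. Let $\Phi$ be the map above for $(f,E)$. Outside $\Phi(E(\overline\bbD))$, take the Beltrami coefficient of $\Psi_z\circ\Phi^{-1}$, and extend it by zero. It is holomorphic in $z$. If $X_z$ is the normalized solution, then $f\star E_z=X_z\circ(f\star E)$, which is holomorphic in $z$.
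\end{proof}

The Grunsky matrix has entries $\sqrt{jk}\,\gamma_{jk}$, where
\[
\log\frac{1/F(w)-1/F(\eta)}{1/w-1/\eta}=-\sum_{j,k\ge1}\gamma_{jk}w^j\eta^k .
\]
It is a contraction \cite{Pom}. We set $I(F)=\infty$ unless it is Hilbert--Schmidt with norm less than $1$. From now on, $J$ stands for either $K$ or $I$. In both cases $J(R_\theta\star F)=J(F)$ and $J(F)=\lim_{r\uparrow1}J(F^{[r]})$.

\begin{proposition}\label{P2.2}
{\rm(a)} $J(F^{[r]})$ is nonnegative and increasing in $r$, and $J$ is lower semicontinuous on $\calS$.

{\rm(b)} Let holomorphic families $F^j$ on $\bbD$ converge pointwise to $F$, and let $P\ge0$ be continuous on $\bbT$. Then
\[
\int P\,J(F_{e^{i\theta}})\,d\theta\le\liminf_j\int P\,J(F^j_{e^{i\theta}})\,d\theta .
\]
The same holds on $\bbC_+$, with $P=1$ and Lebesgue measure on $\bbR$.

{\rm(c)} On $\bbC_+$, $\int J(F_{a+ib})\,da\le\int J(F_a)\,da$ for all $b>0$.
\end{proposition}

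\begin{proof}
For $r<1$ the functional $J_r(F)=J(F^{[r]})$ is continuous on $\calS$, and it is subharmonic along holomorphic families. Indeed, $\log\capa F(r\overline\bbD)$ is the decreasing limit of
\[
\max_{|w_i|\le r}\ \binom n2^{-1}\sum_{1\le i<j\le n}\log|F(w_i)-F(w_j)|,
\]
while $I_r=12\sum_n\frac1n\tr(\Gamma^*\Gamma)^n$, with $\Gamma=\Gamma(F^{[r]})$, is a uniformly convergent sum of powers of Schatten norms. So $\lambda\mapsto J(F^{[\lambda]})$ is subharmonic and radial, and it vanishes at $0$. This gives (a).

The bounded subharmonic function $J_r(F_z)$ lies below the Poisson integral of its boundary values. Integrating and letting $r\uparrow1$ gives (c).

For (b), pass to a subsequence that attains the $\liminf$ and along which the boundary values of $J_r(F^j)$ have a weak-$*$ limit $m$. Then $J_r(F_z)$ lies below the Poisson integral of $m$, so $J_r(F)\le m$ a.e.\ on the boundary. Also $\int Pm\le\liminf\int PJ(F^j)$. Now let $r\uparrow1$.
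\end{proof}

Let $\calH=\calH_+\oplus\calH_-$ be $H^{1/2}(\bbT)$ modulo constants, split into positive and negative frequencies. Put
\[
\norm u^2=\sum_k|k||u_k|^2,\qquad Q(u)=\sum_kk|u_k|^2=\frac1{2\pi i}\int\bar u\,du .
\]
In the bases $e^{ikx}/\sqrt{|k|}$, we view $\Gamma(F)$ as a map from $\calH_-$ to $\calH_+$. For quasisymmetric $h$, the operator $C_hu=u\circ h$ is bounded and invertible on $\calH$, and it preserves $Q$. The graph of $\Gamma(F_h)$ is $C_h\calH_-$ \cite{NS,TT}. Write $C_{\pm\pm}$ for the blocks of $C_h$. It follows that $C_{--}$ is invertible and
\begin{equation}\label{2.1}
\Gamma(F_h)=C_{+-}C_{--}^{-1},\qquad C_{--}^*C_{--}=1+C_{+-}^*C_{+-}.
\end{equation}

With $SF$ the Schwarzian derivative, define
\[
q_K(F)=\Bigl(\frac{wF'}{F}\Bigr)^2-1,\qquad q_I(F)=4w^2SF .
\]
These vanish at $w=0$. By the distortion theorems, their Taylor coefficients $q_k$ grow at most polynomially in $k$, uniformly on $\calS$. So for smooth real $v$ on $\bbT$, the pairing $\jap{v,q_J(F)}=\sum_{k\ge1}v_{-k}q_k$ is an analytic functional.

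\begin{proposition}\label{P2.3}
Let $f_s$, $0\le s\le1$, be a smooth path in $\Diff$ from $\id$ to $f$, with $\partial_sf_s=v_s\,\partial_xf_s$. Then for all $F\in\calS$,
\begin{equation}\label{2.2}
J(f\star F)=J(F)+\im A_f(F),\qquad A_f(F)=\int_0^1\jap{v_s,q_J(f_s\star F)}\,ds .
\end{equation}
The functional $A_f$ is analytic.
\end{proposition}

\begin{remark}
On $\calS^\infty$ this is the integrated form of known variational formulas; compare \cite{TT}. What we need is that it holds on all of $\calS$ with a \emph{bounded} analytic $A_f$.
\end{remark}

\begin{proof}
Analyticity follows from Proposition \ref{P2.1}. First let $F=F_h\in\calS^\infty$, where the welding depends smoothly on $s$. By the group law, it is enough to differentiate at $s=0$. Put $v=v_0$ and $G=G_h$.

We have $K=\log|c|$ with $c=G'(\infty)$. Differentiate $F_s=G_s\circ h\circ f_s$. At the point $y=F(\zeta)$ of the curve, this gives
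\[
\dot F\circ F^{-1}(y)-\dot G\circ G^{-1}(y)=i\zeta F'(\zeta)\,v .
\]
The first term is holomorphic inside the curve and is $O(y^2)$ at $0$. The second is holomorphic outside and is $(\dot c/c)y+O(1)$ at $\infty$. Integrating against $dy/y^2$ gives $2\pi i\,\dot c/c=\int v\,(\zeta F'/F)^2dx$. Hence $\dot K=\im\jap{v,q_K(F)}$.

For $I$, let $C=C_{f_s}$, $\Gamma=\Gamma(F)$ and $\tilde\Gamma=\Gamma(f_s\star F)$. The operator $C$ preserves $Q$ and maps the graph of $\Gamma$ onto that of $\tilde\Gamma$. So
\[
1-\Gamma^*\Gamma=N^*(1-\tilde\Gamma^*\tilde\Gamma)N,\qquad N=C_{--}+C_{-+}\Gamma .
\]
The off-diagonal blocks of $C$ have rapidly decreasing entries. By \eqref{2.1},
\[
I(f_s\star F)-I(F)=12\log\det(1+C_{+-}^*C_{+-})+24\log|\det(1+C_{--}^{-1}C_{-+}\Gamma)| .
\]
The first term is $O(s^2)$. The second has derivative $24\re\tr((v\partial_x)_{-+}\Gamma)$ at $s=0$. Since $\sum jk\gamma_{jk}w^{j+k}=-\frac16w^2SF$,
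\[
\tr((v\partial_x)_{-+}\Gamma)=i\sum_{j,k}jk\,v_{-j-k}\gamma_{jk}=-\tfrac i6\jap{v,w^2SF}.
\]
Hence $\dot I=\im\jap{v,q_I(F)}$. This proves \eqref{2.2} on $\calS^\infty$.

For general $F$, apply \eqref{2.2} to $F^{[r]}$ and let $r\uparrow1$. Lower semicontinuity gives ``$\le$''. The same inequality for $f^{-1}$ and $f\star F$ gives ``$\ge$'', because $\im A_{f^{-1}}(f\star F)=-\im A_f(F)$ on $\calS^\infty$, and so on $\calS$.
\end{proof}

\section{Sum Rules}\label{s3}

Fix $f_0,f_1,\dots$ in $\Diff$. For $|z|\le1$ define
\[
T_{n,z}E=f_n\star E^{[z]},\qquad F^N_z=T_{0,z}\cdots T_{N-1,z}\,\id .
\]
This is a holomorphic family, and $F^N_{e^{i\theta}}=F_{h_{N,\theta}}$.

If $\ell$ is analytic, Schwarz's lemma gives $|\ell(E^{[z]})-\ell(\id)|\le|z|\osc\ell$, where $\osc\ell$ is the diameter of $\ell(\calS)$. Iterating,
\begin{equation}\label{3.1}
\osc(\ell\circ T_{0,z}\cdots T_{N-1,z})\le(2|z|)^N\osc\ell .
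\end{equation}
So $F^N_z$ converges for $|z|<\frac12$, and by Vitali's theorem on all of $\bbD$. The limit $F_z$ is the Schur family. Let $F^{(n)}$ be the Schur family of $(f_n,f_{n+1},\dots)$. By continuity,
\begin{equation}\label{3.2}
F^{(n)}_z=T_{n,z}F^{(n+1)}_z\quad\text{for $z\in\bbD$ and for a.e.\ $z\in\bbT$.}
\end{equation}

For a trigonometric polynomial $P\ge0$ of degree $d$, set
\[
L_P(f_0,\dots,f_d)=\int P(\theta)\bigl[J(f_dR_\theta\cdots R_\theta f_0)-J(f_dR_\theta\cdots R_\theta f_1)\bigr]\frac{d\theta}{2\pi},
\]
where products are compositions, and the second term is $0$ if $d=0$.

\begin{theorem}[Sum Rules]\label{T3.1}
Let $J=K$ or $I$. For every sequence in $\Diff$,
\begin{equation}\label{3.3}
\int J(F_{e^{i\theta}})\frac{d\theta}{2\pi}=\sum_{n=0}^\infty J(f_n).
\end{equation}
If $J(f_n)\to0$, then for every $P$ as above,
\begin{equation}\label{3.4}
\int P(\theta)J(F_{e^{i\theta}})\frac{d\theta}{2\pi}=\lim_{N\to\infty}\sum_{n<N}L_P(f_n,\dots,f_{n+d}).
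\end{equation}
In each identity both sides may be $+\infty$.
\end{theorem}

\begin{remarks}
1. Let $f_n$ be given by \eqref{1.2} and let $E(w)=w/(1-cw)$. Then $T_{n,z}E$ has the same form, with $c$ replaced by $(\alpha_n+zc)/(1+\bar\alpha_nzc)$. So \eqref{3.2} is the Schur algorithm, and $F_z(w)=w/(1-\mathfrak s(z)w)$. Since $E(\bbD)$ is a disk of radius $(1-|c|^2)^{-1}$, \eqref{3.3} for $K$ is \eqref{1.1}.

2. In the same case, $\sigma'=(1-|\mathfrak s|^2)/|1-z\mathfrak s|^2$. So \eqref{3.4} for $K$ is a higher order sum rule of the type in \cite[Theorem 3.6]{BSZ}, up to a term in finitely many $\alpha_n$.
\end{remarks}

\begin{proof}
The function $Z_n(z)=A_{f_n}\bigl((F_z^{(n+1)})^{[z]}\bigr)$ is bounded and holomorphic in $\bbD$. By \eqref{2.2} and \eqref{3.2},
\[
J(F^{(n)}_z)=J(F^{(n+1)}_z)+\im Z_n(z)\quad\text{for a.e.\ }z\in\bbT .
\]
The integral of $P\im Z_n$ involves only the Taylor coefficients of $Z_n$ up to order $d$. By the argument for \eqref{3.1}, changing $f_{n+d+1},f_{n+d+2},\dots$ changes $Z_n$ by $O(|z|^{d+1})$. Replacing these maps by $\id$, we see that the integral is $L_P(f_n,\dots,f_{n+d})$. Call the sum in \eqref{3.4} $\Lambda_N$. Then
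\begin{equation}\label{3.5}
\int PJ(F)\frac{d\theta}{2\pi}=\Lambda_N+\int PJ(F^{(N)})\frac{d\theta}{2\pi}\ge\Lambda_N .
\end{equation}

Take $P=1$. Then \eqref{3.5} gives ``$\ge$'' in \eqref{3.3}, with equality if $f_n=\id$ for large $n$. Since $F^N\to F$, Proposition \ref{P2.2}(b) gives ``$\le$''.

For general $P$, apply \eqref{3.5} and \eqref{3.3} to the sequence cut off after $f_{N+d-1}$. This gives
\[
\int PJ(F^{N+d})\frac{d\theta}{2\pi}\le\Lambda_N+\norm P_\infty\sum_{n=N}^{N+d-1}J(f_n).
\]
By Proposition \ref{P2.2}(b), the left side of \eqref{3.4} is at most $\liminf\Lambda_N$. By \eqref{3.5} it is at least $\limsup\Lambda_N$.
\end{proof}

For the gem we need the following known facts \cite{Pom,TT,Shen}. If $K(F)+I(F)<\infty$, then $F=F_h$, where $h$ is quasisymmetric and absolutely continuous, and $\log h'\in H^{1/2}$. These are the Weil--Petersson homeomorphisms. For them,
\begin{equation}\label{3.6}
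\calE(h):=I(h)+4K(h)=\norm{\log F_h'}^2+\norm{\log G_h'}^2 .
\end{equation}

\begin{theorem}[Gem]\label{T3.2}
The equivalence \eqref{1.6} holds. When its two sides hold, $F_{e^{i\theta}}=F_{h_\theta}$ for a.e.\ $\theta$, with $h_\theta$ a Weil--Petersson homeomorphism. Moreover,
\begin{equation}\label{3.7}
\norm{\log h_{N,\theta}'-\log h_\theta'}\to0\quad\text{in measure with respect to }\theta .
\end{equation}
\end{theorem}

\begin{remark}
The $f_n$ are not assumed to have summable distance from $\id$ in any norm, and no arithmetic condition on $\theta$ appears.
\end{remark}

\begin{proof}
Let $h$ be Weil--Petersson, and put $p=\log F_h'\in\calH_+$, $\rho=\log G_h'\in\calH_-$ and $\Gamma=\Gamma(F_h)$. By \eqref{2.1}, $\norm{C_{--}}^2\le(1-\norm\Gamma^2)^{-1}\le e^{I(h)/12}$. Since $C_h$ commutes with complex conjugation and preserves $Q$, we get $\norm{C_h^{\pm1}}\le2e^{I(h)/24}$. Now $\log h'=\re(p-\rho\circ h)$, so
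\begin{equation}\label{3.8}
\norm{\log(h^{\pm1})'}\le3e^{I(h)/24}\calE(h)^{1/2}.
\end{equation}

For the reverse estimate, let $h\in\Diff$. In $\calH$ we have $p-C_h\rho=\varphi$, where $\varphi=\log h'+i(h(x)-x)$. Hence $\rho=-C_{--}^{-1}\varphi_-$ and $p=\varphi_+-\Gamma\varphi_-$ (compare \cite{FVW}). So $\calE(h)\le3\norm\varphi^2$. If $\norm{\log h'}\le1$, the exponential integrability of $H^{1/2}$ functions gives
\[
\norm{h(x)-x}\le C\norm{h'-1}_{L^2}\le C\norm{\log h'} .
\]
Thus $\sum\calE(f_n)$ and $\sum\norm{\log f_n'}^2$ converge together. With \eqref{3.3}, this proves \eqref{1.6}.

Suppose they converge. For a.e.\ $\theta$ and all $N$, $F^{(N)}_{e^{i\theta}}=F_{g_N}$ with $g_N$ Weil--Petersson. Put $h_\theta=g_0$. By \eqref{3.2} we may compose $g_N$ with a rotation so that $h_\theta=g_N\circ h_{N,\theta}$. Then
\[
\log h_{N,\theta}'-\log h_\theta'=C_{h_\theta}\log(g_N^{-1})'.
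\]
By \eqref{3.3}, $\int\calE(g_N)\frac{d\theta}{2\pi}=\sum_{n\ge N}\calE(f_n)\to0$. So \eqref{3.8} gives \eqref{3.7}.
\end{proof}

\section{Weyl Solutions}\label{s4}

Let $\calV$ be the set of real functions $V$ on $[0,\infty)\times\bbT$ with mean zero in $x$ and with $V_x\in L^2([0,T]\times\bbT)$ for all $T$. Weak convergence in $\calV$ means weak convergence of $V_x$ in each of these spaces. ``Smooth'' means smooth up to $t=0$, with no condition as $t\to\infty$. We write $\norm\cdot_2$ for the norm of $L^2(\bbT,dx/2\pi)$.

Let $\omega=a+ib$ with $b>0$. A \emph{Weyl solution} is a bounded function $u$ with $u,u_x\in L^2([0,\infty)\times\bbT)$ such that
\begin{equation}\label{4.1}
u_t+(\omega+V)u_x=0,\qquad u(0,x)=e^{-ix}+\sum_{k\ge0}\beta_k(\omega)e^{ikx}
\end{equation}
for some numbers $\beta_k(\omega)$. The equation is meant in distributions. It makes each $u_k(t)$ continuous, which gives sense to the boundary condition. The Weyl family is defined by
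\[
1/F_\omega(w)=w^{-1}+\sum_{k\ge0}\beta_k(\omega)w^k .
\]
We write $F^t$ for the Weyl family of $V(t+\cdot\,,\cdot)$.

Our estimates come from one identity. If $y_t+(\omega+V)y_x=\rho$, and $y\in H^1$ locally in $t$, then
\begin{equation}\label{4.2}
\frac d{dt}Q(y)=2b\norm{y_x}_2^2+2\im\int y_x\bar\rho\,\frac{dx}{2\pi}.
\end{equation}

\begin{proposition}\label{P4.1}
Each $V\in\calV$ has a unique Weyl solution, and $F_\omega$ is a holomorphic family in $\calS$. If $V^j\to V$ weakly, the Weyl families converge pointwise on $\bbC_+$.

If $V$ is smooth, then $u$ is smooth in $(t,x,\omega)$ for $t>0$ and holomorphic in $\omega$. For each $\omega$ it is continuous up to $t=0$, and maps $(0,\infty)\times\bbT$ diffeomorphically onto the inside of the Jordan curve $1/F_\omega(\bbT)$ with $0$ removed.
\end{proposition}

\begin{proof}
\emph{Uniqueness.} Let $y$ be the difference of two Weyl solutions, and $y^\varepsilon$ its mollification in $x$. Then $y^\varepsilon$ solves the equation with right side $\rho^\varepsilon=Vy^\varepsilon_x-(Vy_x)^\varepsilon$. The DiPerna--Lions commutator estimate \cite{DL} gives $\norm{\rho^\varepsilon(t)}_2\le C\norm{V_x(t)}_2\norm y_\infty$, and $\norm{\rho^\varepsilon(t)}_2\to0$ for a.e.\ $t$. Since $Q(y^\varepsilon(0))\ge0$, \eqref{4.2} yields
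\[
2b\int_0^t\norm{y_x}_2^2\,ds\le Q(y(t))\le\norm{y_x(t)}_2^2\quad\text{for a.e.\ }t .
\]
The right side tends to zero along a sequence $t\to\infty$. So $y$ is constant, and $y=0$.

\emph{Smooth $V$.} Put $m=\omega+V$ and $\zeta=e^{t+ix}$. The equation in \eqref{4.1} is the Beltrami equation on $|\zeta|>1$ with coefficient
\[
\mu=-\frac{1+im}{1-im}\,\frac\zeta{\bar\zeta},\qquad|\mu|<1 .
\]
Set $\mu=0$ on $\bbD$. The resulting Riemann surface is parabolic, since the function $t/T$ on $[0,T]\times\bbT$ has Dirichlet integral $2\pi/(bT)$. So there is a homeomorphic solution $W:\bbC\to\bbC$ with $W|_\bbD\in\calS$.

Put $u=1/W$ on $|\zeta|\ge1$. It has the mapping property stated, and its Jacobian has modulus $b|u_x|^2$. Each curve $u(t,\cdot)$ surrounds $0$. With Koebe's theorem and the area theorem, these facts give
\begin{equation}\label{4.3}
|u|\le4,\qquad b\int_0^\infty\norm{u_x}_2^2\,dt\le\tfrac12,\qquad\norm{u(t)}_2\le\pi\norm{u_x(t)}_2 .
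\end{equation}
So $u$ is a Weyl solution, and $F_\omega=W|_\bbD$. If $V$ has compact support, $u$ and $F$ are holomorphic in $\omega$ by Ahlfors--Bers.

\emph{Limits.} Let $V^j\to V$ weakly, and let $u^j$ be Weyl solutions obeying the bounds \eqref{4.3}, the last one integrated in $t$. Since $V^ju^j_x=(V^ju^j)_x-V^j_xu^j$, the derivatives of $u^j_k(t)$ are bounded in $L^2[0,T]$ for each $k$. So along a subsequence the Fourier coefficients converge locally uniformly, and $u^j$ converges in $L^2_{\rm loc}$. The limit is a Weyl solution for $V$ with the same bounds. By uniqueness the whole sequence converges.

Every $V\in\calV$ is a weak limit of smooth ones with compact support. This gives existence, holomorphy in $\omega$ and weak continuity. Joint smoothness for smooth $V$ follows from elliptic regularity.
\end{proof}

For smooth $V$ and real $a$, let $\phi_a^{t,T}\in\Diff$ be the flow of \eqref{1.7} from time $t$ to time $T$, with $\omega=a$.

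\begin{proposition}\label{P4.2}
Let $V$ be smooth and $0\le t\le T$. If $F^T$ has a vertical limit at $a\in\bbR$, then so does $F^t$, and $F^t_a=\phi_a^{t,T}\star F^T_a$.
\end{proposition}

\begin{proof}
We may take $t=0$. Write $\phi_a=\phi_a^{0,T}$ and let $E\in\calS^\infty$. Take $\bbD$ together with the cylinder $[0,T]\times\bbT$, with the complex structure above. Attach the outside of $E(\bbD)$ by identifying $(T,x)$ with $E(e^{ix})$. Uniformize this sphere by a map $W$ with $W(\infty)=\infty$ and $W|_\bbD\in\calS$, and put $\calT_\omega E=W|_\bbD$. By Ahlfors--Bers this is holomorphic in $\omega$. Our complex structure is smooth up to the boundary, so $F^T_\omega\in\calS^\infty$. By construction,
\begin{equation}\label{4.4}
F_\omega=\calT_\omega F^T_\omega .
\end{equation}

We claim that $\calT_{a+ib}E\to\phi_a\star E$ as $b\downarrow0$. Let $u=1/W$ on the cylinder. Let $u^0$ be the smooth solution of $u^0_t+(a+V)u^0_x=0$ with $u^0(0,\cdot)=1/(\phi_a\star E)$. Then $y=u-u^0$ solves $y_t+(\omega+V)y_x=-ibu^0_x$. By \eqref{4.2},
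\[
Q(y(0))-Q(y(T))\le\frac b2\int_0^T\norm{u^0_x}_2^2\,dt=O(b).
\]
The function $y(0)$ has no negative frequencies, so $Q(y(0))=\norm{y(0)}^2$. Also $y(T)=\psi\circ E$, where $\psi$ is holomorphic outside $E(\overline\bbD)$ and vanishes at $\infty$. So $-\pi Q(y(T))$ is the Dirichlet integral of $\psi$. It follows that $\norm{y(0)}\to0$ and $\norm{y(T)}_2\to0$.

It remains to control the mean of $y(0)$. Let $\varrho_t+((a+V)\varrho)_x=0$ with $\varrho(0,\cdot)=1$. Then
\[
\frac d{dt}\int\varrho y\,dx=-ib\int\varrho u_x\,dx .
\]
The integral of this over $[0,T]$ is $O(\sqrt b)$, because $u$ obeys the area bound in \eqref{4.3}. The claim follows.

So each Taylor coefficient of $\calT_\omega E$ is the Poisson integral of the corresponding coefficient of $\phi_a\star E$. The latter is bounded and jointly continuous on $\bbR\times\calS$. Hence $\calT$ extends continuously to $(\bbC_+\cup\bbR)\times\calS$, with $\calT_aE=\phi_a\star E$. Now let $b\downarrow0$ in \eqref{4.4}.
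\end{proof}

The coefficient sides will come from the behavior for large $b$. Put
\[
e_K(t)=\frac12\int_0^{2\pi}V^2\,dx,\qquad e_I(t)=\int_0^{2\pi}(V_x^2-V^2)\,dx .
\]
Each is a sum of the $|V_k(t)|^2$ with nonnegative weights, since $V_0=0$.

\begin{proposition}\label{P4.3}
Let $V$ be smooth and $T>0$.

{\rm(a)} For large $b$, we have $C^{-1}e^{-bt}\le|u(t,x;a+ib)|\le Ce^{-bt}$ for all $t\le T$, with $C$ independent of $a$, $b$ and $x$.

{\rm(b)} $\pi b\im\jap{V(t),q_J(F^t_{ib})}\to e_J(t)$ as $b\to\infty$, uniformly for $t\le T$.
\end{proposition}

\begin{proof}
Use the coordinate $\zeta=e^{i(x-\omega t)}$, so that $|\zeta|=e^{bt}$. The Beltrami coefficient becomes
\[
\mu=\frac{-iV}{2b-iV}\,\frac\zeta{\bar\zeta}.
\]
Let $R=e^{b(T+1)}$, and let $\mu_1$ be $\mu$ cut off to $|\zeta|<R$. Then $\norm{\mu_1}_\infty=O(1/b)$. The normalized solution $W_1$ for $\mu_1$ is $(1+O(1/b))$-quasiconformal. The H\"older distortion estimates \cite{AIM} therefore give $|W_1(\zeta)|\asymp|\zeta|$ for $1\le|\zeta|\le R$. On $|\zeta|<R$ we have $W=\Psi\circ W_1$, where $\Psi$ is univalent on a disk of radius $R/C$, with $\Psi(0)=0$ and $\Psi'(0)=1$. Koebe's growth theorem gives (a).

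For (b) we take $t=0$; the estimates are uniform over shifts of $V$ by $t\le T$. Let $\ell=\jap{V(0),q_J(\cdot)}$ and $F_1=W_1|_\bbD$. The family $\lambda\mapsto\Psi(\lambda F_1)/\lambda$ is holomorphic for $|\lambda|<R/C$. It equals $F_1$ at $0$ and $F_{ib}$ at $1$. By Schwarz's lemma,
\[
\ell(F_{ib})-\ell(F_1)=O(1/R).
\]
The solution for $\lambda\mu_1$ is holomorphic for $|\lambda|<b/C$. So $\ell(F_1)$ equals its first variation at $\id$, up to $O(b^{-2})$.

Write elements of $\calS$ as $w(1+\sum_{k\ge1}c_kw^k)$. The first variation formula for the Beltrami equation gives
\[
\delta c_k=-\frac1\pi\int\mu_1\zeta^{-k-2}\,dA=\frac{iV_k(0)}{kb}+O(b^{-2}),
\]
uniformly in $k$. Also $\delta q_K=\sum2k\,\delta c_kw^k$ and $\delta q_I=\sum4(k^3-k)\,\delta c_kw^k$. Since $V_k(0)$ decays rapidly, $\pi b\im\ell(F_{ib})$ tends to
\[
2\pi\sum_{k\ge1}|V_k(0)|^2=e_K(0)\qquad\text{or}\qquad4\pi\sum_{k\ge1}(k^2-1)|V_k(0)|^2=e_I(0),
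\]
according to the choice of $J$.
\end{proof}

\section{The Continuous Case}\label{s5}

\begin{theorem}\label{T5.1}
Let $J=K$ or $I$. For every $V\in\calV$,
\begin{equation}\label{5.1}
\int_\bbR J(F_a)\,da\le\int_0^\infty e_J(t)\,dt .
\end{equation}
If $V$ is smooth, equality holds, and both sides may be $+\infty$.
\end{theorem}

\begin{remarks}
1. If $V$ is smooth and vanishes for $t\ge T$, then $F_a$ is the welding of the flow map $\phi_a^{0,T}$. So the Loewner energy of the flow, integrated over the drift $a$, is exactly $\iint(V_x^2-V^2)$. No smallness is assumed.

2. The field has one $x$-derivative in $L^2$, while finite Loewner energy means $\frac32$ derivatives \cite{Shen}. To first order in $V$, this gain is the half derivative in the Plancherel formula for the Radon transform.
\end{remarks}

\begin{proof}
Let $V$ be smooth and fix $T$. The function
\[
Z(\omega)=\int_0^T\jap{V(t),q_J(F^t_\omega)}\,dt
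\]
is bounded and holomorphic on $\bbC_+$. The path $s\mapsto\phi_a^{T-s,T}$ has $v_s=a+V(T-s,\cdot)$, and constants pair to zero with $q_J$. So Propositions \ref{P2.3} and \ref{P4.2} give
\[
J(F_a)=J(F^T_a)+\im Z(a)\quad\text{for a.e.\ }a .
\]
Multiply by $b^2/(a^2+b^2)$ and integrate. By Poisson's formula, the last term contributes $\pi b\im Z(ib)$. Let $b\to\infty$. Monotone convergence and Proposition \ref{P4.3}(b) yield
\begin{equation}\label{5.2}
\int J(F_a)\,da=\int J(F^T_a)\,da+\int_0^Te_J(t)\,dt .
\end{equation}
This proves ``$\ge$'' in \eqref{5.1} for smooth $V$, with equality when $V$ has compact support.

Now let $V\in\calV$. Mollify in $x$, average forward translates in $t$, and multiply by a cutoff in $t$. None of these increases $\int e_J$. So $V$ is a weak limit of smooth fields of compact support, for which $\int e_J$ is no larger. Propositions \ref{P4.1} and \ref{P2.2}(b) give \eqref{5.1}.
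\end{proof}

\begin{corollary}\label{C5.2}
Let $V$ be smooth with $V_x\in L^2([0,\infty)\times\bbT)$. For a.e.\ $a$ there is a Weil--Petersson homeomorphism $h_a$ with $F_a=F_{h_a}$. As $T\to\infty$, $\norm{\log(\phi_a^{0,T})'-\log h_a'}\to0$ in measure.
\end{corollary}

\begin{proof}
By Theorem \ref{T5.1}, $\int(I+4K)(F^T_a)\,da\to0$. Repeat the last paragraph of the proof of Theorem \ref{T3.2}, with Proposition \ref{P4.2} in place of \eqref{3.2}.
\end{proof}

\section{The Inverse Problem}\label{s6}

\begin{theorem}\label{T6.1}
Let $F$ be a holomorphic family on $\bbC_+$ with values in $\calS$. Then $F$ is the Weyl family of some $V\in\calV$ with $V_x\in L^2([0,\infty)\times\bbT)$ if and only if
\begin{equation}\label{6.1}
\int_\bbR\bigl[K(F_a)+I(F_a)\bigr]\,da<\infty .
\end{equation}
In that case $V$ can be chosen so that both identities in \eqref{1.8} hold.
\end{theorem}

\begin{remark}
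With \eqref{5.1}, this says that $\int(I+2K)(F_a)\,da$ is the minimum of $\iint V_x^2$ over all $V\in\calV$ whose Weyl family is $F$.
\end{remark}

We use the solution of the nonlinear Riemann--Hilbert problem.

\begin{theorem}[Shnirelman \cite{Shn}, Forstneri\v c \cite{For}; see also \cite{Weg}]\label{T6.2}
Let $\gamma_z$, $z\in\bbT$, be a smooth family of smooth Jordan curves, each surrounding $0$. Fix $z_0\in\bbT$ and $p\in\gamma_{z_0}$. There is exactly one function $g$, holomorphic on $\bbD$ and continuous and zero-free on $\overline\bbD$, such that $g(z)\in\gamma_z$ for all $z\in\bbT$ and $g(z_0)=p$. It is smooth on $\overline\bbD$.
\end{theorem}

We apply this on $\Sigma=\bbC_+\cup\bbR\cup\{\infty\}$, identified with $\overline\bbD$ by the Cayley transform.

\begin{proposition}\label{P6.3}
Let $F$ be any holomorphic family on $\bbC_+$ and let $\varepsilon>0$. Put
\begin{equation}\label{6.2}
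E_\omega=(F_{\omega+i\varepsilon})^{[\lambda(\omega)]},\qquad\lambda(\omega)=\exp\bigl(-\varepsilon\sqrt{1-i\omega}\bigr).
\end{equation}
Then $E$ is the Weyl family of a smooth $V\in\calV$.
\end{proposition}

\begin{proof}
On $\Sigma$ we have $|\lambda|\le e^{-\varepsilon}$, and $\lambda$ vanishes to infinite order at $\infty$. By Cauchy's estimates, $E_\omega(w)$ is smooth on $\Sigma\times\overline\bbD$ and agrees with $w$ to infinite order at $\omega=\infty$. For real $t$ and $a$ let
\[
\gamma_{t,a}=e^{-iat}/E_a(\bbT),\qquad\gamma_{t,\infty}=\bbT .
\]
This curve is parametrized by $1/H$, where $H=E_a^{[e^{-iat}]}$. The parametrization is smooth in all variables, including at $a=\infty$. Let $g(t,x;\cdot)$ be the solution from Theorem \ref{T6.2} for these curves with $g(t,x;\infty)=e^{-ix}$. By uniqueness,
\begin{equation}\label{6.3}
g(0,x;\omega)=1/E_\omega(e^{ix}).
\end{equation}

We show next that $g$ is smooth in all variables and that $g_x$ has no zeros. At $g=1/H(\zeta)$, a normal to $\gamma_{t,a}$ is $n=g\,\zeta H'(\zeta)/H(\zeta)$. The function $\zeta H'/H$ has a logarithm that is continuous in $(a,\zeta)\in\partial\Sigma\times\overline\bbD$. So along $\partial\Sigma$, $n$ has the same winding number as $g$, which is zero. Hence $n$ is a positive multiple of a smooth zero-free holomorphic function $N$ on $\Sigma$.

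Up to a positive factor, the linearized boundary condition is therefore $\eta\mapsto\re(\eta/N)$. On holomorphic functions of any H\"older class $C^{k,\alpha}$, this map is onto, with kernel $i\bbR N$. Prescribing the tangential component of $\eta(\infty)$ makes it an isomorphism. The implicit function theorem and uniqueness now show that $g$ is smooth in $(t,x,\omega)$. The derivative $g_x$ lies in the kernel and is nonzero at $\infty$. So it has no zeros on $\Sigma$.

Put $u=e^{i\omega t}g$. For real $\omega$, $u$ takes values in the curve $1/E_\omega(\bbT)$, which does not depend on $(t,x)$. So the function
\[
\frac{u_t}{u_x}=\frac{i\omega g+g_t}{g_x},
\]
which is holomorphic on $\bbC_+$, is real on $\bbR$. At infinity,
\[
g=e^{-ix}\bigl(1+\kappa(t,x)/\omega+O(\omega^{-2})\bigr)
\]
with $\kappa$ smooth, and this expansion can be differentiated in $t$ and $x$. It gives $u_t/u_x=-\omega+i\kappa_x+O(1/\omega)$. So $\omega+u_t/u_x$ is bounded, holomorphic and real on $\bbR$. Hence it is a real constant, namely $i\kappa_x$. Thus $V=-i\kappa_x$ is real, smooth and of mean zero, and $u_t+(\omega+V)u_x=0$.

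Fix $\omega\in\bbC_+$. By Koebe's theorem and the maximum principle, $|u|\le4e^{-bt}$. The Jacobian of $u$ has constant sign and modulus $b|u_x|^2$. So a point $y\ne0$ off the Jordan curve $u(0,\cdot)$ has as many preimages as the modulus of the winding number of that curve about $y$. This is at most one. Hence $b\iint|u_x|^2\le16\pi$. By \eqref{6.3}, $u$ is the Weyl solution of $V$, and its Weyl family is $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T6.1}]
Necessity follows from \eqref{5.1}. Assume \eqref{6.1}, and let $E^\varepsilon$ and $V^\varepsilon$ be given by Proposition \ref{P6.3}. By Theorem \ref{T5.1} and Proposition \ref{P2.2}(a),(c), for each choice of $J$,
\[
\int e_J[V^\varepsilon]\,dt=\int J(E^\varepsilon_a)\,da\le\int J(F_{a+i\varepsilon})\,da\le\int J(F_a)\,da .
\]
Since $e_I+2e_K=\int V_x^2\,dx$, the functions $V^\varepsilon_x$ are bounded in $L^2$. Let $V$ be a weak limit along a sequence $\varepsilon\to0$. We have $E^\varepsilon\to F$ pointwise, so by Proposition \ref{P4.1} the Weyl family of $V$ is $F$.

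Each $\int e_J$ is a bounded nonnegative quadratic form in $V_x\in L^2$, and so is weakly lower semicontinuous. Hence $\int e_J[V]\,dt\le\int J(F_a)\,da$. The reverse inequality is \eqref{5.1}.
\end{proof}

\section{Uniqueness}\label{s7}

\begin{theorem}\label{T7.1}
If $V_1,V_2\in\calV$ are smooth and have the same Weyl family, then $V_1=V_2$.
\end{theorem}

\begin{remark}
No decay as $t\to\infty$ is needed. This is the analog of the uniqueness half of Verblunsky's theorem.
\end{remark}

\begin{proof}
By Proposition \ref{P4.1}, the Weyl solutions $u_1$ and $u_2$ are diffeomorphisms of $(0,\infty)\times\bbT$ onto the same domain. Fix $(t_0,x_0)$ with $t_0>0$. Define smooth functions $\tau(\omega)>0$ and $\xi(\omega)\in\bbR$ by
\[
u_1(\tau,\xi;\omega)=u_2(t_0,x_0;\omega).
\]
Applying $\partial_{\bar\omega}$ and using \eqref{4.1}, we get
\begin{equation}\label{7.1}
\xi_{\bar\omega}=(\omega+V_1(\tau,\xi))\,\tau_{\bar\omega}.
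\end{equation}
With $c=a+V_1(\tau,\xi)$, this reads $\xi_a=c\tau_a-b\tau_b$ and $\xi_b=c\tau_b+b\tau_a$. The relation $\xi_{ab}=\xi_{ba}$ then becomes
\begin{equation}\label{7.2}
\Delta(b\tau)=b\,(\partial_xV_1)(\tau,\xi)\,|\nabla\tau|^2 .
\end{equation}

Choose $M>|\partial_xV_1|$ on $t\le t_0+1$, and let $\Theta(t)=1-e^{-Mt}$. Where $\tau<t_0+1$, \eqref{7.2} gives
\[
\Delta(b\Theta(\tau))=b\,\Theta'(\tau)(\partial_xV_1-M)|\nabla\tau|^2\le0 .
\]
So $U=b\,\Theta(\min(\tau,t_0))$ is superharmonic on $\bbC_+$.

By Proposition \ref{P4.3}(a), $\tau\ge t_0-C/B$ on the line $b=B$ when $B$ is large. On the strip $0<b<B$, the function $U-b\,\Theta(t_0-C/B)$ is then bounded and superharmonic, with nonnegative boundary values. So it is nonnegative. Letting $B\to\infty$ gives $\tau\ge t_0$ on $\bbC_+$.

Thus $u_1^{-1}\circ u_2$ does not decrease $t$. By symmetry neither does its inverse, so $\tau\equiv t_0$. By \eqref{7.1} the real function $\xi$ is holomorphic, and hence constant in $\omega$. We conclude that $u_2(t,x;\omega)=u_1(t,\xi(t,x);\omega)$ for all $\omega$.

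Substituting into \eqref{4.1} gives
\[
\xi_t+(\omega+V_2)\xi_x=\omega+V_1(t,\xi)\quad\text{for all }\omega .
\]
So $\xi=x+\delta(t)$, with $\delta'(t)=V_1(t,x+\delta)-V_2(t,x)$. Averaging over $x$ shows that $\delta$ is constant. Since $u_1$ and $u_2$ are the same injective function at $t=0$, $\delta=0$ modulo $2\pi$. Hence $V_1=V_2$.
\end{proof}

\end{document}
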